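\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\ep{\epsilon}
\def\la{\lambda}
\def\FF{\mathcal{F}}
\def\HH{\mathcal{H}^1}
\def\XX{\mathcal{X}}
\def\WW{\mathcal{W}}
\def\Z{\mathbb{Z}}
\def\dist{\mathrm{dist}}
\def\qed{\hfill$\square$\bigskip}

\begin{document}

\title{Smooth curves in the range of planar Brownian motion and random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Planar Brownian motion $W$ almost covers a smooth curve. We prove that with probability one, for every $\ep>0$ there is a $C^1$ arc $\Gamma$ with
\[
\mathrm{length}(\Gamma\cap W[0,1])\ge(1-\ep)\,\mathrm{length}(\Gamma).
\]
In particular, the range of $W$ is not purely unrectifiable. The tangent of $\Gamma$ can be given the modulus of continuity $(\log 1/r)^{-\theta}$ for any $\theta<1/2$. If $\theta>1/2$, all arcs with this modulus meet the range in length zero. No $C^1$ arc is covered entirely. For a random walk in $\Z^2$ with $2+\delta$ moments, whose range has density of order $1/\log n$, we find an increasing lattice path of length of order $\sqrt n$ nearly all of whose sites are visited.
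\end{abstract}

\section{Introduction}

Consider a random walk $S_n$ in $\Z^2$ with symmetric i.i.d.\ steps, strongly aperiodic in the sense of \cite{Sp}. Suppose that the steps have identity covariance and a finite moment of some order $2+\delta>2$. Write
\begin{equation}
\mathcal R(n)=\{S_1,\dots,S_n\},\qquad W[0,t]=\{W_s\,;\,0\le s\le t\}
\end{equation}
for the range of the walk and the range of a planar Brownian motion $W$.

Dvoretzky and Erd\H os \cite{DE} found that $|\mathcal R(n)|\sim 2\pi n/\log n$. Bass and Rosen \cite{BR} expanded $|\mathcal R(n)|/n$ almost surely to all orders in $1/\log n$, as Le Gall \cite{LG} had done for the Wiener sausage. Thus the range misses having positive density by a logarithm, and $W[0,1]$ has dimension two but no area.

This paper asks whether a set so nearly two-dimensional can be dense along a curve. Pemantle \cite{Pe} proved that $W[0,1]$ contains no line segment. The least dimension of an arc in $W[0,1]$ is unknown; see Burdzy \cite{Bu} and the open problems in \cite{MP}. It is at most $5/4$ by Zhan \cite{Zh}. A set is \emph{purely unrectifiable} if it meets every rectifiable curve in a set of zero length. Fractal percolation has this property however close its dimension is to two, by Buczolich, J\"arvenp\"a\"a, J\"arvenp\"a\"a, Keleti and P\"oyht\"ari \cite{BJ}. These results suggest that $W[0,1]$ is purely unrectifiable as well. We show that it is not, and we find the degree of smoothness at which the answer changes.

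Let $\HH$ denote length. For $\theta>0$, a $C^1$ arc is of \emph{class} $\mathcal C^\theta$ if its unit tangent $\tau$, as a function of arclength, satisfies
\begin{equation}
|\tau(s)-\tau(t)|=O\big((\log 1/|s-t|)^{-\theta}\big)\qquad\mbox{as }|s-t|\to0 .
\end{equation}
Arcs are compact and have positive length. The main theorem is as follows.

\begin{theorem}\label{t1}
Let $0<\theta<1/2$. Almost surely, for every $\ep>0$ there is an arc $\Gamma$ of class $\mathcal C^\theta$ such that
\begin{equation}\label{main}
\HH(\Gamma\cap W[0,1])\ge(1-\ep)\,\HH(\Gamma).
\end{equation}
\end{theorem}

The exponent $1/2$ cannot be raised, and $\ep$ cannot be zero.

\begin{theorem}\label{t2}
Almost surely, the following hold.

(i) $\HH(\Gamma\cap W[0,1])=0$ simultaneously for all arcs $\Gamma$ of class $\mathcal C^\theta$, $\theta>1/2$.

(ii) $W[0,1]$ contains no $C^1$ arc.
\end{theorem}

Each part contains Pemantle's theorem on segments. We do not settle the case $\theta=1/2$, nor whether $W[0,1]$ contains an entire rectifiable arc.

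Call a lattice path \emph{increasing} if each of its steps is $(1,0)$ or $(0,1)$.

\begin{theorem}\label{t3}
For each $\ep>0$ there is $c>0$ such that for all large $n$ the following has probability at least $1-\ep$: some increasing path $\pi$ satisfies
\begin{equation}
|\pi|\ge c\sqrt n,\qquad |\pi\cap\mathcal R(n)|\ge(1-\ep)|\pi| .
\end{equation}
\end{theorem}

Since $\mathcal R(n)$ has diameter of order $\sqrt n$, the longest increasing chain in $\mathcal R(n)$ has exact order $\sqrt n$ in probability. The Dvoretzky--Erd\H os logarithm is absent.

The following heuristic explains the exponent. Let $\ell_k(x)$ be the occupation density near $x$ at the $k$'th scale. For fixed $x$, the sequence $\sqrt{\ell_k(x)}$ has steps of size about one, and it is eventually absorbed at $0$. Now let $x$ lie on a polygon, each piece of which may be bent by an angle $\beta_k$ to the left or to the right. Choosing the side with more occupation gives $\sqrt{\ell_k}$ a drift of order $\sqrt{\beta_k}$. This prevents absorption when $\beta_k\gg1/k$. The length stays bounded when $\sum\beta_k^2<\infty$. The two requirements are compatible, and beyond scale $k$ the tangent then oscillates by $(\sum_{j>k}\beta_j^2)^{1/2}\gg k^{-1/2}$.

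The square-root gain from a small bend is not new. It underlies the theorem of Leighton and Shor \cite{LS} on grid matching, and the construction of Ding and Goswami \cite{DG} for first-passage percolation in the Gaussian free field. The problem here is to keep most points of the curve away from an absorbing state at all scales. For Theorem \ref{t2} we use Lupu's form \cite{Lu} of the isomorphism theorem of \cite{EK}, together with a chaining bound of Leighton--Shor type. Local times on families of curves were studied earlier by Bass and Khoshnevisan \cite{BK}.

Section \ref{s2} introduces occupation densities conditioned on a time skeleton. Section \ref{s3} measures the gain from one bend. In Sections \ref{s4}--\ref{s5} we build the curve and prove Theorem \ref{t1}. Section \ref{s6} carries the construction over to random walks by strong approximation. After a comparison with the Gaussian free field in Section \ref{s7}, we prove the two parts of Theorem \ref{t2} in Sections \ref{s8} and \ref{s9}. The estimates for Brownian bridges are in Appendix \ref{app}.

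\section{Occupation densities given a skeleton}\label{s2}

Fix $0<\theta<1/2$ and choose exponents
\begin{equation}
\theta+\tfrac12<b<1,\qquad 1<a<2-b .
\end{equation}
Set $\beta_k=k^{-b}$ and $L_k=k^a$. Let $k_0$ be a large integer and $T=k_0^2$. In Sections \ref{s2}--\ref{s6} and the appendix, $k\ge k_0$, and the constants $c,C$ depend on neither $k$ nor $k_0$.

Put $r_{k_0}=1$, and let $r_{k+1}/r_k$ be the power of $2$ in $(k^{-50}/2,k^{-50}]$. Then
\begin{equation}\label{size}
\log(T/r_{k+1}^2)\le Ck\log k .
\end{equation}
The $k$'th \emph{skeleton} is the sequence $W_{jr_k^2}$, $0\le j\le T/r_k^2$. It generates a $\sigma$-field $\FF_k$, which increases with $k$. We write $P_k,E_k$ for conditional probability and expectation given $\FF_k$. With $D(x,r)$ the disc of center $x$ and radius $r$, define
\begin{equation}
\ell_k(x)=\frac1{\pi r_{k+1}^2}\,E_k\int_0^T1\{W_s\in D(x,r_{k+1})\}\,ds .
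\end{equation}
This is a time divided by an area, so it is unchanged by Brownian scaling.

Let $G_k\in\FF_k$ be the event that all steps of the $k$'th skeleton have length at most $k^2r_k$, and that no disc of radius $r_k$ contains more than $k^5$ of its points. Call $x$ \emph{regular} if its distance from the $k$'th skeleton is at least $k^{-8}r_k$. Set $B(x)=D(x,k^2r_{k+1})$. Finally, with $s_i=2ir_{k+1}^2$, let
\begin{equation}\label{nu}
\nu_k(A)=\#\{i\ge0\,:\,s_i<T,\ W_{s_i}\in A,\ |W_{s_{i+1}}-W_{s_i}|\le r_{k+1}\}.
\end{equation}
The next two lemmas are proved in Appendix \ref{app}. In them, points and sets may be chosen $\FF_k$-measurably.

\begin{lemma}\label{l1}
$P(G_k^c)\le e^{-k^3}$. On $G_k$ we have $\ell_k(x)\le1$ for all $x$ at distance more than $3k^2r_k$ from the $k$'th skeleton.
\end{lemma}

\begin{lemma}\label{l2}
On $G_k$, let $x$ be regular, $\ell=\ell_k(x)$ and $y\in B(x)$. Then
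\begin{equation}\label{mean}
|\ell_k(y)-\ell|\le k^{-4},\qquad |E_k\ell_{k+1}(y)-\ell|\le k^{-4}.
\end{equation}
If also $\ell\ge k$, then
\begin{equation}\label{var}
E_k(\ell_{k+1}(y)-\ell)^2\le C\ell\log k,\qquad P_k(\ell_{k+1}(y)<\ell/2)\le k^{-4},
\end{equation}
and for every $A\subset B(x)$ of area $Mr_{k+1}^2$ with $M\ge1$,
\begin{equation}\label{count}
P_k(\nu_k(A)\le cM\ell)\le Ck^{-1}\log k .
\end{equation}
\end{lemma}

\section{Bending a segment}\label{s3}

Let $\Lambda$ be a large absolute constant, fixed in the next proof. Let $\la_k$ be the power of $2$ such that
\begin{equation}
\Lambda r_{k+1}/\beta_k\le\la_k<2\Lambda r_{k+1}/\beta_k .
\end{equation}
Let $I$ be an interval of length $\la_k$, and let $f$ be an $\FF_k$-measurable affine function on $I$ with $|f'|\le1/2$. Let $x$ be the midpoint of its graph. For $t\in I$ put
\begin{equation}\label{bend}
f^\pm(t)=f(t)\pm\beta_k\,\dist(t,\partial I),\qquad Y^\pm(t)=\ell_{k+1}(t,f^\pm(t)).
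\end{equation}
The graphs of $f^\pm$ and their $r_{k+1}$-neighborhoods lie in $B(x)$.

\begin{lemma}\label{l3}
On $G_k$, if $x$ is regular and $\ell=\ell_k(x)\ge k$, then
\begin{equation}\label{gain}
E_k\Big|\int_I(Y^+-Y^-)\,dt\Big|\ge c\la_k\sqrt{\beta_k\ell}.
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l3}:}
Scale so that $r_{k+1}=1$, and condition on $\mathcal G=\sigma(W_{s_i};\,s_i\le T)\supset\FF_k$. For a given $i$, write $(w_0,w_1,w_2)=(W_{s_i},W_{s_i+1},W_{s_i+2})$. Given $\mathcal G$, the midpoints $w_1$ are independent Gaussian vectors with mean $(w_0+w_2)/2$ and covariance half the identity.

Let $\mu^\pm$ be the measure $dt$ on the graph of $f^\pm$. Let $\chi$ be the uniform density on $D(0,r_{k+2})$, and let $p_v$ be the density of $W_v$. The integral in (\ref{gain}) equals $\sum_iZ_i$, where
\begin{equation}\label{Zi}
Z_i=\int_0^2\!\!\int(p_{v_s}*\chi)(y-\bar w_s)\,(\mu^+-\mu^-)(dy)\,ds .
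\end{equation}
Here $\bar w_s$ interpolates $w_0,w_1,w_2$ linearly, and $v_s=u(1-u)$ with $u$ the fractional part of $s$. The $Z_i$ are independent given $\mathcal G$.

Let $I'$ consist of the points of $I$ at distance between $\la_k/8$ and $3\la_k/8$ from its left end. Let $A$ be the $1$-neighborhood of the graph of $f^+$ over $I'$. Consider an index $i$ counted by $\nu_k(A)$. Over $I'$ we have $f^+-f^-\ge\Lambda/4$, and both slopes are at most $1$. So in $D(w_0,\Lambda/10)$ the measure $\mu^+-\mu^-$ agrees with the measure $dt$ on one straight line. This line passes within distance $1$ of $w_0$. Let $\mathbf n$ be a unit normal to it.

First replace $\mu^+-\mu^-$ in (\ref{Zi}) by this line measure. If $|w_1-w_0|\le1$, the integral is at least an absolute constant $c_1>0$. If $|w_1-w_0-R\mathbf n|\le1$, it is at most
\[
C\int_0^1v_s^{-1/2}\exp\big(-(Rs-4)_+^2/2v_s\big)\,ds .
\]
Fix $R$ so that this is below $c_1/4$. In both cases $\bar w$ stays in $D(w_0,R+2)$. All the measures involved give mass at most $2\rho$ to discs of radius $\rho$. Hence we can fix $\Lambda$ so large that the replacement changes (\ref{Zi}) by less than $c_1/8$.

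Each of the two cases has conditional probability bounded below. So if $Z_i'$ are conditionally independent copies of the $Z_i$, then $E(|Z_i-Z_i'|\mid\mathcal G)\ge c$ for each of the $\nu_k(A)$ indices. By symmetrization, Khintchine's inequality and the Cauchy--Schwarz inequality,
\[
E\Big(\Big|\sum_iZ_i\Big|\ \Big|\ \mathcal G\Big)\ge c\,E\Big(\Big(\sum_i(Z_i-Z_i')^2\Big)^{1/2}\ \Big|\ \mathcal G\Big)\ge c\sqrt{\nu_k(A)} .
\]
The area of $A$ is at least $c/\beta_k$. By (\ref{count}), the left side of (\ref{gain}) is therefore at least $c\sqrt{\ell/\beta_k}\ge c\la_k\sqrt{\beta_k\ell}$.
\qed

\section{Construction of the curve}\label{s4}

We define piecewise linear functions $f_k$ on $[0,1]$, with $f_k$ measurable for $\FF_k$. Start from $f_{k_0}=0$. Given $f_k$, cut $[0,1]$ into \emph{blocks} of length $\la_k$. Since $\la_k$ divides $\la_{k-1}/2$, $f_k$ is affine on each block. Let $U_k$ be the union of the blocks on which $|f_k'|\le1/2$.

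Off $U_k$, set $f_{k+1}=f_k$. On a block $I\subset U_k$, apply (\ref{bend}) with $f=f_k$, and let $f_{k+1}$ be whichever of $f^\pm$ has the larger value of $\int_IY^\pm\,dt$, taking $f^+$ in a tie. Then $U_{k+1}\subset U_k$ and $|f_k'|<1$. The $f_k$ converge uniformly to a limit $f$, with
\begin{equation}\label{unif}
\|f-f_k\|_\infty\le Cr_{k+1}.
\end{equation}

We measure how much of the curve is close to absorption by
\begin{equation}
\Psi_k(\ell)=\min(1,L_k/\ell),\qquad V_k=\int_{U_k}\Psi_k\big(\ell_k(t,f_k(t))\big)\,dt .
\end{equation}
Let $H\in\FF_{k_0}$ be the event that $|W_j|\le1$ for $j=0,\dots,T$. Note that $P(H)\ge e^{-CT}$.

\begin{lemma}\label{l4}
With $\eta=2-a-b\in(0,1)$, we have $E(V_k\mid H)\le Ck_0^{-\eta}$ for all $k\ge k_0$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l4}:}
On $H$, each of the $T$ bridges contributes at least $c$ to $\ell_{k_0}(t,0)$, for $0\le t\le1$. So $V_{k_0}\le Ck_0^{a-2}$. By Lemma \ref{l1}, $P(G_k^c\mid H)\le e^{-k}$. Since $V_{k+1}\le1$, it suffices to prove that
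\begin{equation}\label{rec}
E_kV_{k+1}\le V_k+Ck^{-1-\eta}\qquad\mbox{on }G_k .
\end{equation}

On $G_k$, at most $Ck^5/r_k$ skeleton points lie within $r_k$ of the graph of $f_k$. Hence the blocks over which this graph has a point that is not regular have total length at most
\begin{equation}\label{irreg}
Ck^5r_k^{-1}(k^{-8}r_k+\la_k)\le Ck^{-3}.
\end{equation}
Let $I$ be any other block in $U_k$, and use the notation of Section \ref{s3}. By (\ref{mean}), $I$ contributes $\la_k(\Psi_k(\ell)+O(k^{-4}))$ to $V_k$. If $\ell\le L_k$, then $\Psi_k(\ell)=1\ge\Psi_{k+1}$, which is all we need.

Suppose that $\ell>L_k$. For all $y\ge0$,
\begin{equation}\label{taylor}
\Psi_{k+1}(y)\le\frac{L_{k+1}}{\ell}\Big(1-\frac{y-\ell}{\ell}+2\,\frac{(y-\ell)^2}{\ell^2}\Big)+1\{y<\ell/2\}.
\end{equation}
Let $Y$ be the one of $Y^\pm$ that is selected. Then
\[
\int_IY\,dt=\frac12\int_I(Y^++Y^-)\,dt+\frac12\Big|\int_I(Y^+-Y^-)\,dt\Big| .
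\]
Put $y=Y(t)$ in (\ref{taylor}). We estimate the linear term by (\ref{mean}) and Lemma \ref{l3}. We bound the quadratic term and the indicator by their sums over both signs, and apply (\ref{var}). This gives
\[
\frac1{\la_k}E_k\int_I\Psi_{k+1}(Y)\,dt\le\frac{L_{k+1}}\ell\Big(1-c\sqrt{\frac{\beta_k}\ell}+\frac{C\log k}\ell\Big)+2k^{-4}.
\]
Now $\beta_k\ell\ge k^{a-b}$, so the last term in parentheses is absorbed by the one before it. Also $L_{k+1}\le(1+3/k)L_k$. The right side is thus at most
\[
\frac{L_k}\ell\Big(1+\frac3k-c\sqrt{\frac{\beta_k}\ell}\,\Big)+2k^{-4}.
\]
The factor in parentheses exceeds $1$ only when $\ell\ge c\beta_kk^2$. So the whole expression is at most $\Psi_k(\ell)+Ck^{a+b-3}$. Summing over blocks proves (\ref{rec}).
\qed

\section{Smoothness of the curve}\label{s5}

The next lemma holds for every choice of signs in the construction.

\begin{lemma}\label{l5}
Let $\ep>0$. If $k_0$ is large, there are a compact set $K\subset\bigcap_kU_k$ of measure at least $1-\ep$ and a function $F\in C^1[0,1]$ such that $F=f$ on $K$, $|F'|\le\ep$, and the graph of $F$ is of class $\mathcal C^\theta$.
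\end{lemma}

\noindent{\bf Proof of Lemma \ref{l5}:}
Choose $\theta<\theta'<b-1/2$. On $[0,1]$ with Lebesgue measure, $(f_k')$ is a martingale with increments bounded by $\beta_k$. By Azuma's maximal inequality,
\[
\big|\{t:\sup\nolimits_{j\ge k}|f_j'(t)-f_k'(t)|>k^{-\theta'}\}\big|\le2\exp(-ck^{2b-1-2\theta'}).
\]
Let $K$ be the set of $t$ such that for all $k\ge k_0$
\begin{equation}\label{K}
\dist(t,\tfrac12\la_k\Z)\ge\la_k/k^2,\qquad\sup_{j\ge k}|f_j'(t)-f_k'(t)|\le k^{-\theta'}.
\end{equation}
This set is compact, and its measure tends to $1$ as $k_0\to\infty$. On $K$ all the slopes are at most $k_0^{-\theta'}$, so $K\subset\bigcap U_k$. The slopes converge on $K$ to a function $g$.

Take $s\ne t$ in $K$, and let $k\ge k_0$ be least with $|s-t|\ge\la_k/k^2$. By minimality and (\ref{K}), $f_k$ is affine between $s$ and $t$. The function $f_{k+1}-f_k$ has slope at most $\beta_k$, and $\|f-f_{k+1}\|_\infty\le|s-t|/k$ by (\ref{unif}). Therefore
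\begin{equation}\label{whit}
|g(s)-g(t)|+\Big|\frac{f(s)-f(t)}{s-t}-g(t)\Big|\le Ck^{-\theta'}.
\end{equation}
Let $\omega(u)=(\log(e^2/u))^{-\theta}$, a concave modulus on $[0,1]$. By (\ref{size}), $\omega(|s-t|)\ge c(k\log k)^{-\theta}$. So the right side of (\ref{whit}) is at most $\ep'\omega(|s-t|)$, where $\ep'\to0$ as $k_0\to\infty$.

This is the hypothesis of the Whitney--Glaeser extension theorem \cite[Chapter VI]{St}. The theorem gives a $C^1$ function $F$ with $F=f$ and $F'=g$ on $K$, such that $F'$ has modulus of continuity $C\ep'\omega$. In particular $|F'|\le k_0^{-\theta'}+C\ep'$.
\qed

\noindent{\bf Proof of Theorem \ref{t1}:}
Fix $\ep>0$ and take $k_0$ large. Almost surely $G_k$ holds for all large $k$. Suppose that $t\in K$ and that $(t,f(t))$ is outside the compact set $W[0,T]$. Then Lemma \ref{l1} gives $\Psi_k(\ell_k(t,f_k(t)))=1$ for all large $k$. By Fatou's lemma and Lemma \ref{l4}, the measure of the set of such $t$ has conditional mean at most $Ck_0^{-\eta}$ given $H$.

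So with positive probability this measure is at most $\ep$. In that case $W[0,T]$ covers a proportion at least $(1-2\ep)/(1+\ep)\ge1-3\ep$ of the graph of $F$.

Let $A_t$ be the event that $W[0,t]$ covers a proportion at least $1-3\ep$ of some arc of class $\mathcal C^\theta$. It is the projection of a Borel set, hence measurable after completion. It increases with $t$. By scaling, $P(A_t)=P(A_T)>0$ for all $t$. Blumenthal's zero-one law gives $P(\bigcap_{t>0}A_t)=1$. Now let $\ep\to0$ along a sequence.
\qed

\section{Range and increasing lattice paths}\label{s6}

\noindent{\bf Proof of Theorem \ref{t3}:}
It is enough to find the path with probability bounded below as $n\to\infty$. Indeed, we can then split the walk into a large fixed number of independent pieces.

Take $k_0$ large in terms of $\ep$, and let $N=\sqrt{n/T}$. By Einmahl \cite{Ei} (see also \cite[Section 3]{BR}), the walk can be coupled with a Brownian motion so that up to time $n$ they differ by $O(n^{1/p})$ in probability, for some $p>2$. Let $O$ be the rotation by $\pi/4$. After scaling and rotating, we have $\gamma\in(0,1/4)$ and, for each $n$, a Brownian motion $W$ such that
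\begin{equation}\label{strong}
P\Big(\sup_{t\le T}|N^{-1}S_{[N^2t]}-OW_t|\le n^{-\gamma}\Big)\to1 .
\end{equation}
Let $k$ be the largest integer with $r_{k+1}\ge n^{-\gamma}$. By (\ref{size}), $k\ge c\log n/\log\log n$. Since $a>1$,
\begin{equation}\label{Lk}
L_k/\log n\to\infty .
\end{equation}

Run the construction of Section \ref{s4} up to stage $k$. Call $t\in[0,1]$ \emph{rich} if $\nu_k(D(x,r_{k+1}))\ge cL_k$ for $x=(t,f_k(t))$, with $c$ from (\ref{count}). By Lemmas \ref{l4} and \ref{l5}, (\ref{irreg}) and (\ref{count}), the set of $t$ that are not rich has expected measure at most $\ep/8$ given $H$. So with probability at least $P(H)/2$ its measure is at most $\ep/4$.

As $|f_k'|<1$, the curve $t\mapsto NO(t,f_k(t))$ increases in both coordinates. The sum of its coordinates is $\sqrt2Nt$. At $t=j/(\sqrt2N)$, round the first coordinate down and the second up. This gives an increasing path $z_0,z_1,\dots$ with at least $N$ sites.

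Put $R=Nr_{k+1}$ and $n_i=[N^2s_i]$. Call a site $z$ \emph{thick} if there are at least $cL_k$ indices $i$ with both $S_{n_i}$ and $S_{n_{i+1}}$ in $D(z,4R)$. On the event in (\ref{strong}), $z_j$ is thick whenever some $t$ within $1/(\sqrt2N)$ of $j/(\sqrt2N)$ is rich. So with probability at least $P(H)/3$, there is an increasing path of at least $N$ sites, of which a proportion at least $1-\ep/2$ are thick.

This last event depends only on the sequence $(S_{n_i})$. When it occurs, choose such a path $\pi$ as a function of that sequence, and condition on the sequence. The walk then consists of independent bridges of length $2R^2+O(1)$, where $R\to\infty$.

Consider a bridge with both ends in $D(z,4R)$, and count its visits to $z$ during its middle third. By the local limit theorem \cite{Sp}, this count has mean at least $c$ and second moment at most $C\log R$. The bridge therefore hits $z$ with probability at least $c/\log n$. A thick site is missed with probability at most $\exp(-cL_k/\log n)$, which tends to $0$ by (\ref{Lk}). By Markov's inequality, $|\pi\cap\mathcal R(n)|\ge(1-\ep)|\pi|$ with conditional probability tending to $1$.
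\qed

\section{Range and the Gaussian free field}\label{s7}

Sections \ref{s7}--\ref{s9} do not use the notation of Sections \ref{s2}--\ref{s6}. Let $Q=(-8,8)^2$ and $Q_N=NQ\cap\Z^2$, with unit conductances and Dirichlet Green function $G$. From the inner endpoint of each boundary edge, start a Poisson number, of mean $1/2$, of simple random walks stopped on leaving $Q_N$. Let $\XX$ be the set of sites that they visit. The \emph{cable graph} is the union of the edges, regarded as segments.

We use the following facts from \cite{EK,Lu}; see also \cite[Section 2]{ALS}.

\begin{enumerate}
\item[(a)] Let $\phi$ be a Gaussian free field on the cable graph with boundary value $0$, independent of the walks. On a larger probability space there is a free field $\Phi$ with boundary value $1$ such that $\Phi^2=\phi^2+2\mathcal L$. Here $\mathcal L\ge0$ is the local time of the cable version of the walks, and it is positive on every edge they cross.
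\item[(b)] Given $|\phi|$, the signs of $\phi$ on the components of $\{\phi\ne0\}$ are independent and symmetric. Let $\mathcal A$ be the part of $\{\Phi\ne0\}$ connected to the boundary. Then $\Phi>0$ on $\mathcal A$. Given the walks, $\mathcal L$ and $\phi$, the signs of $\Phi$ on the other components are independent and symmetric.
\item[(c)] Given $\mathcal A$ and $\Phi|_{\mathcal A}$, the field $\Phi$ off $\mathcal A$ is a free field with boundary value $0$.
\end{enumerate}
In particular, $\mathcal A$ contains $\XX$ and every component of $\{\phi\ne0\}$ that meets $\XX$.

\begin{lemma}\label{l6}
(i) $E(\Phi(z)\mid\XX)\ge0$ for all $z$. Let $r$ be small and $N\ge N_0(r)$. If $z\in[-6N,6N]^2$ and $\dist(z,\XX)\le rN$, then
\begin{equation}\label{key}
E(\Phi(z)\mid\XX)\ge c\sqrt{\log(1/r)} .
\end{equation}
(ii) Let $B\subset[-6,6]^2$ be a square of side at most $1$, and let $\bar\Phi_B$ be the average of $\Phi$ over $NB\cap\Z^2$. For large $N$ and all $u>0$,
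\[
P(\XX\cap NB\ne\emptyset,\ \bar\Phi_B\le-u)\le e^{-cu^2}.
\]
The constants $c$ are absolute.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l6}:}
Write $z\leftrightarrow\XX$ if the component of $z$ in $\{\phi\ne0\}$ meets $\XX$. By (a) and (b),
\[
E(\Phi(z)\mid\XX)=E(|\Phi(z)|\,;\,z\in\mathcal A\mid\XX)\ge E(|\phi(z)|\,;\,z\leftrightarrow\XX\mid\XX).
\]
Now fix $\XX$, and let $h$ be the conditional mean of $\phi(z)$ given $\phi|_\XX$. If $z\not\leftrightarrow\XX$, reversing the sign of the component of $z$ leaves $h$ unchanged. Therefore
\[
E|h|=E(\phi(z)\,\mathrm{sgn}\,h)=E(\phi(z)\,\mathrm{sgn}\,h\,;\,z\leftrightarrow\XX)\le E(|\phi(z)|\,;\,z\leftrightarrow\XX).
\]
The variable $h$ is centered Gaussian. Its variance is the mean of $G(\cdot,z)$ at the point where a walk from $z$ first hits $\XX$ or leaves $Q_N$. With probability at least $c$, that walk makes a loop around $D(z,rN)$ before leaving $D(z,3rN)$. It then hits $\XX$, because each point of $\XX$ is joined within $\XX$ to the boundary. Since $G(\cdot,z)\ge c\log(1/r)$ on $D(z,3rN)$, we obtain (\ref{key}).

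For (ii), condition as in (c) and suppose that $\mathcal A$ contains a site of $NB$. By the same loop argument, a walk started in $NB$ spends expected time at most $CN^2|B|$ there before hitting $\mathcal A$. So $\bar\Phi_B$ is a nonnegative number plus a centered Gaussian variable of variance at most $C$.
\qed

We now pass to Brownian motion. Let $\mathcal E_N$ be the event that one of the walks reaches $[-N,N]^2$. The capacity of this square in $Q_N$ is bounded below, so $P(\mathcal E_N)\ge c$. On $\mathcal E_N$, follow the first such walk, in a fixed ordering, from its entrance point until it is at distance $N$ from that point. Let $\WW_N\subset\XX/N$ be the rescaled trace.

Along a subsequence, the law of $\WW_N$ given $\mathcal E_N$ converges in the Hausdorff metric to that of
\begin{equation}
\WW=\xi+W[0,\sigma]\subset[-2,2]^2 .
\end{equation}
Here $\sigma$ is the exit time of the unit disc, and $\xi$ is an independent random point. The assertions of Theorem \ref{t2} are invariant under translations and dilations, and $W[0,1]$ is bounded. So it suffices to prove them for $\WW$.

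We write $\Phi^0$ for the continuum Dirichlet free field in $Q$. Any finite family of rescaled averages of $\Phi$, over squares or against continuous functions, converges in law to the same family for $1+\Phi^0$.

\section{Curves that meet the range in zero length}\label{s8}

We may assume that $1/2<\theta<1$. Fix $\kappa\ge1$. Let $\mathcal C$ be the compact class of functions $F:[-4,4]\to[-4,4]$ with $|F'|\le\kappa$ and
\[
|F'(s)-F'(t)|\le\kappa\,(\log(e/|s-t|))^{-\theta},\qquad|s-t|\le1 .
\]
Constants may now depend on $\kappa$ and $\theta$. Let $\mu_f$ be the measure $dt$ on the graph of $f$. Let $\psi_f=\mu_f*\chi_k$, where $\chi_k$ is a smooth probability density supported in $D(0,2^{-k})$. Set $Y_f=\langle\Phi^0,\psi_f\rangle$.

Let $F_j$ be the linear interpolation of $F$ on the mesh $2^{-j}\Z$. Let $\pi_jF$ be obtained from $F_j$ by rounding its values on the mesh to $2^{-j}(j+1)^{-4}\Z$. Each increment of $\pi_jF$ has at most $C(j+1)^4$ possible values. So $\mathcal N_j=\pi_j\mathcal C$ satisfies
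\begin{equation}\label{net}
\log|\mathcal N_j|\le C2^j\log(j+2).
\end{equation}

\begin{lemma}\label{l7}
For $k\ge2$, $\ E\max_{f\in\mathcal N_k}Y_f\le Ck^{3/4-\theta/2}\sqrt{\log k}$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l7}:}
For smooth $u$, $\int u\,d(\mu_f-\mu_g)$ is a signed integral of $\partial_2u$ over the region between the two graphs. It is thus at most $\|\nabla u\|_2\|f-g\|_1^{1/2}$. Convolution with $\chi_k$ does not increase $\|\nabla u\|_2$. Hence
\[
\mathrm{Var}(Y_f-Y_g)\le C\|f-g\|_1 .
\]
Similarly, $\mathrm{Var}\,Y_f\le C$. By (\ref{net}) and a union bound, there is a random variable $\Xi$ with $E\Xi\le C$ such that $|Y_f|\le\Xi$ on $\mathcal N_0$ and
\[
|Y_f-Y_g|\le\Xi\,\big(2^j\log(j+2)\,\|f-g\|_1\big)^{1/2},\qquad f\in\mathcal N_j,\ g\in\mathcal N_{j+1},\ j\ge0 .
\]

For $F\in\mathcal C$, let $b_j=\|F_{j+1}'-F_j'\|_2$. Then $\|\pi_{j+1}F-\pi_jF\|_1\le C2^{-j}(b_j+(j+1)^{-4})$. Consequently
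\begin{equation}\label{chain}
|Y_{\pi_kF}|\le C\,\Xi\sqrt{\log k}\,\Big(1+\sum_{j<k}\sqrt{b_j}\Big).
\end{equation}
By orthogonality, $\sum_{j\ge m}b_j^2=\|F'-F_m'\|_2^2\le Cm^{-2\theta}$. By H\"older's inequality, $\sum_{m\le j<2m}\sqrt{b_j}\le Cm^{3/4-\theta/2}$. Sum this over powers of two $m\le k$ and insert the result in (\ref{chain}).
\qed

\noindent{\bf Proof of Theorem \ref{t2}(i):}
Let $r=(\kappa+3)2^{-k}$ with $k$ large. By Jensen's inequality and Lemma \ref{l6}(i),
\[
E\max_{f\in\mathcal N_k}\sum_z\Phi(z)\psi_f(z/N)\ge c\sqrt k\;E\Big(\max_{f\in\mathcal N_k}\sum_{z:\,\dist(z/N,\WW_N)<r}\psi_f(z/N)\,;\,\mathcal E_N\Big).
\]
Divide by $N^2$ and let $N\to\infty$. Since each $\psi_f$ has mass $8$, we get
\[
8+E\max_{f\in\mathcal N_k}Y_f\ge c\sqrt k\;E\max_{f\in\mathcal N_k}\int_{\dist(x,\WW)<r}\psi_f(x)\,dx .
\]
For $F\in\mathcal C$ we have $\|\pi_kF-F\|_\infty\le(\kappa+1)2^{-k}$. So for $f=\pi_kF$ the last integral is at least $\mu_F(\WW)$. Lemma \ref{l7} now gives
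\[
E\sup_{F\in\mathcal C}\mu_F(\WW)\le Ck^{1/4-\theta/2}\sqrt{\log k}\longrightarrow0 .
\]
Thus the supremum vanishes almost surely, for all integers $\kappa$ and all rational $\theta\in(1/2,1)$. The same holds with the two coordinates exchanged. Finally, the part in $[-2,2]^2$ of any arc in the theorem is covered by finitely many graphs of these two kinds.
\qed

\section{Arcs contained in the range}\label{s9}

We use the Markov property of $\Phi^0$; see \cite[Chapter 1]{BP}. On an open square $B\subset Q$ we have $\Phi^0=h_B+\Phi_B$, where $h_B$ is harmonic and $\Phi_B$ is a Dirichlet free field in $B$. For disjoint squares the fields $\Phi_B$ are independent.

Let $B^*$ be the concentric square of half the side. Suppose that $B'$ has its center in $B^*$, and side $\rho\le1/4$ times that of $B$. Then $h_{B'}-h_B$ is a centered Gaussian field determined by $\Phi_B$. Its variance at the center of $B'$ is $\frac1{2\pi}\log(1/\rho)+O(1)$. Its oscillation on $B'^*$ has Gaussian tails, uniformly in $\rho$.

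\begin{lemma}\label{l8}
There is $\ep_0>0$ with the following property. Let $J\subset[-3,3]$ be an interval and let $\zeta>0$. There are deterministic families $\mathcal B_k$ of at most $C^k$ squares in $[-6,6]^2$, of side at most $1$, where $C$ does not depend on $k$. For large $k$, with probability at least $1-\zeta$, the graph of every $\ep_0$-Lipschitz function $J\to[-3,3]$ meets $B^*$ for some $B\in\mathcal B_k$ on which $1+\Phi^0$ has average less than $-k/2$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{l8}:}
Let $m$ be a large integer, $\rho=e^{-\sqrt m}$ and $\ep_0=\rho/20$. Say that an $\ep_0$-Lipschitz graph \emph{passes through} a square if it spans the square horizontally and, at the abscissa of the center, is within one tenth of the side from the center.

We define the children of a square $B$ in coordinates where it has center $0$ and side $1$. For each $y\in\frac\rho{10}\Z$ with $|y|\le1/9$, there is a \emph{row} of $m$ children, with side $\rho$ and centers $(i/5m,y)$, $1\le i\le m$. A graph that passes through $B$ passes through all the children in some row.

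Call a child $B'$ \emph{low} if $h_{B'}-h_B\le-1$ on $B'^*$. Every square is \emph{$0$-blocking}. A square is \emph{$(k+1)$-blocking} if each row has a child that is low and $k$-blocking. This depends only on $\Phi_B$. A graph that passes through a $k$-blocking square $B$ passes through a descendant $B'$ of generation $k$ with $h_{B'}-h_B\le-k$ on $B'^*$.

Let $q_k$ be the probability that a square is not $k$-blocking. We claim that $q_k\le1/10$ for all $k$ if $m$ is large. Enclose the child centered at $(i/5m,y)$ in the square $B''$ of side $1/5m$ centered at $(i/5m,y')$, where $y'$ is the point of $\frac1{100m}\Z$ nearest to $y$. There are $O(m^2)$ such squares. With probability $1-o(1)$ as $m\to\infty$, all of them satisfy $h_{B''}-h_B\le C\log m$ on $B''^*$.

Within one row the squares $B''$ are disjoint. So the $m$ events
\[
\{h_{B'}-h_{B''}\le-1-C\log m\mbox{ on }B'^*,\ \mbox{ and $B'$ is $k$-blocking}\}
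\]
are independent. The variance of $h_{B'}-h_{B''}$ is of order $\sqrt m$, so each event has probability at least $(1-q_k)/3$. Hence
\[
q_{k+1}\le o(1)+Ce^{\sqrt m}\big(1-(1-q_k)/3\big)^m ,
\]
with $o(1)$ independent of $k$. The claim follows by induction from $q_0=0$.

Now cut $J$ into $n$ equal intervals of length $s$. Over each, consider the squares of side $s$ whose centers have heights in $\frac s{10}\Z\cap[-4,4]$. Each of our graphs passes through a sequence of $n$ such squares, with consecutive heights differing by at most $s/10$. There are at most $C_Jn3^n$ such sequences. Fix $n$ so large that $C_Jn(3/10)^n<\zeta/2$. Then with probability at least $1-\zeta/2$, every sequence contains a $k$-blocking square.

Let $\mathcal B_k$ consist of the squares $B'^*$, where $B'$ runs over the descendants of generation $k$ of these finitely many initial squares $B$. As $k\to\infty$, with probability tending to $1$ we have $h_B\le k/8$ on every $B^*$, and every $\Phi_{B'}$ has average at most $k/8$ over $B'^*$. The second statement holds because these are at most $C^k$ Gaussian variables of bounded variance. The lemma follows.
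\qed

\noindent{\bf Proof of Theorem \ref{t2}(ii):}
Fix $J$ and $\zeta$, and then a large $k$. The event in Lemma \ref{l8} is an open condition on finitely many averages. So for large $N$ it holds for the averages $\bar\Phi_B$ with probability at least $1-2\zeta$. By Lemma \ref{l6}(ii), the probability that some $B\in\mathcal B_k$ meets $\XX/N$ and has $\bar\Phi_B<-k/2$ is at most $C^ke^{-ck^2}<\zeta$.

Thus, with probability at least $1-3\zeta$, every graph in Lemma \ref{l8} meets $B^*$ for some $B\in\mathcal B_k$ disjoint from $\XX/N$. Condition on $\mathcal E_N$ and let $N\to\infty$. We find that $\WW$ contains one of these graphs with probability at most $C\zeta$, where $C$ is absolute. This probability is therefore $0$.

Taking all $J$ with rational endpoints, we see that $W[0,1]$ almost surely contains no $\ep_0$-Lipschitz graph. By rotation invariance, the same holds after any rotation by a rational angle. Every $C^1$ arc has a subarc which becomes an $\ep_0$-Lipschitz graph under such a rotation.
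\qed

\appendix
\section{Estimates for Brownian bridges}\label{app}

We return to the notation of Section \ref{s2} and scale so that $r_k=1$. Write $r=r_{k+1}\le k^{-50}$. The time horizon is now at most $e^{Ck\log k}$. Given $\FF_k$, the path consists of independent bridges of unit duration, and $W_s$ has density
\[
q(s,y)=p_{v_s}(y-\bar W_s).
\]
Here $\bar W$ is the linear interpolation of the skeleton, and $v_s=u(1-u)$ with $u$ the fractional part of $s$.

\medskip\noindent{\bf Proof of Lemma \ref{l1}:}
A step exceeds $k^2$ with probability $e^{-k^4/2}$. From any starting point, the expected number of skeleton points in a given disc of radius $2$ is at most $Ck\log k$, because $p_j\le1/j$. By Khasminskii's lemma, the probability that at least $k^5$ of the points $W_i$, $i\ge j$, lie in $D(W_j,2)$ is at most $2\exp(-ck^4/\log k)$. A union bound over $j$ gives the first assertion.

For the second, if $y\in D(x,r)$ then $|y-\bar W_s|\ge k^2$ for all $s$. So $q(s,y)\le e^{-k^3}$.
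\qed

\noindent{\bf Proof of Lemma \ref{l2}:}
Let $\mathcal J$ be the set of $i$ with $\dist(s_i,\Z)\ge k^{-20}$ and $|\bar W_{s_i}-x|\le k^2$. On $G_k$, at most $Ck^9$ bridges start in $D(x,2k^2)$. Hence $2r^2|\mathcal J|\le Ck^9$. Let $s\in[s_i,s_{i+1}]$ and $|y-x|\le2k^{-48}$.

If $i\notin\mathcal J$, there are two cases. Either $v_s\le2k^{-20}$ and, by regularity, $|y-\bar W_s|\ge k^{-8}/2$; or else $|y-\bar W_s|\ge k^2/2$. In both cases $q(s,y)\le e^{-k^3}$.

If $i\in\mathcal J$, then $v_s\ge k^{-20}/4$. So $|\nabla_yq|\le Ck^{30}$ and $|\partial_sq|\le Ck^{40}$, and therefore $|q(s,y)-q(s_i,x)|\le Ck^{-18}$.

It follows that, uniformly in such $y$,
\begin{equation}\label{flat}
\int q(s,y)\,ds=\ell+O(k^{-9}),\qquad2r^2\sum_{i\in\mathcal J}q(s_i,y)=\ell+O(k^{-9}).
\end{equation}
Averaging the first relation over discs of radii $r_{k+1}$ and $r_{k+2}$ gives (\ref{mean}).

Next, write $\ell_{k+1}(y)=\sum_jY_j$, where
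\[
Y_j=E(O_j\mid\FF_{k+1}),\qquad O_j=\frac1{\pi r_{k+2}^2}\int_{j-1}^j1\{W_s\in D(y,r_{k+2})\}\,ds .
\]
The $Y_j$ are nonnegative, and independent under $P_k$. For $j-1\le s<t<j$, the density of $W_t$ given $\FF_k$ and $W_s$ is at most
\begin{equation}\label{dens}
C/\min(t-s,\,j-t).
\end{equation}
Therefore
\[
E_kY_j^2\le E_kO_j^2\le C\,E_kO_j\int_0^1\min(r_{k+2}^{-2},1/u)\,du\le C\log k\;E_kY_j .
\]
Summing over $j$ gives the first bound in (\ref{var}). The second follows from the inequality
\[
P\Big(\sum Y_j\le\sum EY_j-u\Big)\le\exp\Big(-u^2\Big/\Big(2\sum EY_j^2\Big)\Big),
\]
valid for independent nonnegative variables. It gives the bound $\exp(-ck/\log k)$.

For (\ref{count}), let $i\in\mathcal J$ and condition also on $W_{s_i}=y\in A$. The increment $W_{s_{i+1}}-W_{s_i}$ is Gaussian. Its mean has length at most $Ck^{22}r^2\le r$, and each coordinate has variance between $r^2$ and $2r^2$. So its length is at most $r$ with probability at least $c$. By (\ref{flat}), $E_k\nu_k(A)\ge cM\ell$.

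Write $\nu_k(A)=\sum_j\nu^{(j)}$, according to the bridge in which $[s_i,s_{i+1}]$ lies. The terms are independent under $P_k$. By (\ref{dens}), given the path up to time $s_{i+1}$, the expected number of later times $s_{i'}$ in the same bridge with $W_{s_{i'}}\in A$ is at most $CM\log(1/r)$. Hence $E_k(\nu^{(j)})^2\le CM\log k\;E_k\nu^{(j)}$. The conditional variance of $\nu_k(A)$ is thus at most $CM\log k\;E_k\nu_k(A)$. Chebyshev's inequality gives (\ref{count}).
\qed

\end{document}
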